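\documentclass[11pt]{article}
\usepackage[hmargin={3.0cm,3.0cm},vmargin={3.0cm,3.0cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage{enumerate}
\usepackage[titletoc,title]{appendix}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ii}{\mathsf{i}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\Bs}{\mathfrak{B}^{\infty}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\nn}{\mathsf{n}}

\begin{document}

\begin{center}
{\Large\bf Interaction-round-a-face and the existence of a mass gap}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
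\end{center}

\begin{abstract}
The standard solutions of the Yang-Baxter equation are elliptic, trigonometric, or rational in the spectral parameter, and this type is expected to decide whether the lattice model is massive or critical. This paper proves such a statement for all unitary interaction-round-a-face (IRF) and vertex models that have finitely many spin values and the difference property. If the weights are periodic along the line on which they are unitary, then the associated quantum chain has a spectral gap in every translation-invariant ground state, with an explicit lower bound. This includes every elliptic solution. For the remaining trigonometric and rational solutions, arbitrarily many levels of the open chain approach the lowest one, and the infinite chain is gapless unless all of its ground states are classical. The proofs do not use a Bethe ansatz, positivity of the weights, crossing symmetry, or analyticity assumptions.
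\end{abstract}

\tableofcontents

\section{Introduction}

The Yang-Baxter equation is the basic integrability condition for two-dimensional lattice models of statistical mechanics and their quantum chains \cite{Baxter}. Its solutions are usually sorted into elliptic, trigonometric (or hyperbolic), and rational types. The same hierarchy appears in the quasi-classical limit, where Kels \cite{Kels} has used it to pass from the interaction-round-a-face (IRF) form of the Yang-Baxter equation to a list of consistent five-point equations. For the lattice models themselves, the hierarchy is expected to describe the phase. Elliptic solutions should be massive, rational solutions should be critical, and trigonometric solutions should be one or the other according to the direction of their period.

This expectation comes from calculations for individual models, such as the eight-vertex model \cite{JKM}, the dilute $A_3$ model \cite{BNW}, and the higher-spin chains \cite{Takhtajan,Babujian}. These calculations assume that the low-lying states are given by particular solutions of Bethe equations, or that eigenvalues have a particular analytic structure. Rigorous results are much more limited. Gaps have been proved for free fermions \cite{LSM}, for frustration-free chains and their small perturbations \cite{AKLT,KN,Yarotsky}, and recently for the spin-one Heisenberg chain with boundary fields \cite{OpenAI}. Among interacting integrable models, the massive and critical regimes are best understood for the six-vertex and Potts models \cite{DGHMT,ADW,DKLM}, through their positivity and their Bethe ansatz. The Lieb-Schultz-Mattis theorem \cite{LSM,AL} excludes a unique gapped ground state under symmetry assumptions, which fail for example for integer spin. For general quantum chains the existence of a gap is undecidable \cite{BCLP}.

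This paper shows that for integrable chains the question is answered by the Yang-Baxter equation itself. Let $R(t)$ be a unitary solution, where $t$ is real and $R(0)=1$, and let the local Hamiltonian be $h=-\ii R'(0)$. The two cases to be considered are
\begin{align}\nonumber
R(\tau)\ \text{is a scalar for some }\tau>0,
\qquad\text{and}\qquad
R'(t)R(t)^{-1}\to0\ \text{modulo scalars}.
\end{align}
Every elliptic, trigonometric, or rational solution belongs to one of these cases.

There are two main results. In the first case, the chain has a gap in every translation-invariant ground state (Theorem \ref{thm:gap}). In the second case, arbitrarily many levels of the open chain approach the lowest one, and the infinite chain is gapless unless the local terms of the Hamiltonian commute in every ground state (Theorem \ref{thm:gapless}). There is no restriction on the number of spin values or on the signs of the weights, and no underlying quantum group is required.

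The proofs use the lattice boost $K=\sum_k k\,h_k$. This is the generator of Baxter's corner transfer matrix \cite{Baxter}, and its formal action as a shift of the spectral parameter was found by Tetel'man, Sogo and Wadati, and Thacker \cite{Tetelman,SW,Thacker}. It was also observed by Baxter that periodicity quantises the spectrum of the corner transfer matrix. The new ingredient here is a bound for the Doppler effect: in a ground state, a boost by a bounded rapidity changes the energy of any excitation by at most a bounded factor. The boosted energy is also the rate at which the transfer matrix rotates the phase of the excitation. Over one period this phase has to return to its initial value, which is impossible for an excitation of very small positive energy.

Section \ref{sec:flows} defines the chains and derives a family of commuting flows from the Yang-Baxter equation. Section \ref{sec:results} states the main results and lists examples, and it may be read directly after Section \ref{sec:chain}. The proofs are given in Section \ref{sec:proofs}, followed by the explicit elliptic, trigonometric, and rational cases. The required locality estimates are proved in Appendix \ref{app:loc}.

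\section{IRF equations to commuting flows}\label{sec:flows}

\subsection{Face operators}\label{sec:face}

Fix a finite, strongly connected, directed graph which is not a single cycle. Loops and multiple edges are allowed, and the vertices are the values of the spins. A configuration of the sites $i,\ldots,j$ is a path with $j-i$ steps, and $a_k$ denotes its vertex at site $k$. A graph without multiple edges gives an IRF model, and a graph with one vertex and $d$ loops gives a $d$-state vertex model.

Let $\B_{[i,j]}$ be the algebra of operators on the Hilbert space spanned by these paths which do not change $a_i$ and $a_j$. It embeds into the algebra of any larger interval, and $\B_{[i,j]}$ commutes with $\B_{[i',j']}$ whenever $j\leq i'$. Elements of these algebras are called local. Their norm completion is denoted by $\B$, and $\sigma$ denotes the shift by one site to the right.

The Boltzmann weight of a face with spins $a,b,c,d$ is regarded as the matrix element of an operator $R(t)$ between the paths $(a,b,c)$ and $(a,d,c)$. Its copy in $\B_{[k-1,k+1]}$ is written as $R_k(t)$, and the same convention is used for other operators on two-step paths. Throughout this paper, $R(t)$ is a continuously differentiable family of unitary operators, defined for $t\in\mathbb{R}$, that satisfies $R(0)=1$ and the IRF Yang-Baxter equation
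\begin{align}\label{YBE}
R_k(s)\,R_{k+1}(s+t)\,R_k(t)=R_{k+1}(t)\,R_k(s+t)\,R_{k+1}(s).
\end{align}
Note that $R(-t)$ then satisfies the same assumptions.

Solutions are usually presented as meromorphic face operators $U(u)$, which satisfy \eqref{YBE} together with
\begin{align}\label{usual}
U(0)=1,\qquad U(u)U(-u)=\varrho(u)\,1,\qquad U(u)^*=U(u)\quad (u\in\mathbb{R}).
\end{align}
In that case $U(\ii t)U(\ii t)^*=\varrho(\ii t)$, so $\varrho(\ii t)$ has a real meromorphic square root along the real $t$-axis, and $R(t)=U(\ii t)/\sqrt{\varrho(\ii t)}$ has the required properties.

\subsection{Quantum chains and ground states}\label{sec:chain}

Define the self-adjoint operators
\begin{align}
b(t)=-\ii R'(t)R(t)^{-1},\qquad h=b(0),
\end{align}
and let $\eta(t)$ be the difference between the largest and smallest eigenvalues of $b(t)$. Write $\eta=\eta(0)$, and assume that $\eta>0$, since otherwise $h$ is a scalar. The Hamiltonian is the formal sum $H=\sum_k h_k$, and its finite parts are denoted by
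\begin{align}
H(i,j)=\sum_{i<k<j}h_k\ \in\B_{[i,j]}.
\end{align}

In this paper a {\it ground state} is a $\sigma$-invariant state $\omega$ of $\B$ which minimises $\omega(h_0)$ among all $\sigma$-invariant states. Ground states exist by compactness. Multiplying $R(t)$ by $e^{\ii ct}$ preserves the assumptions and $\eta(t)$, and adds $c$ to $h$. Thus $h$ will be normalised so that
\begin{align}\label{norm}
\omega(h_0)=0\ \text{ for ground states},\qquad\text{and consequently}\qquad \|h\|\leq\eta.
\end{align}

With this normalisation there is a constant $C_0$ such that
\begin{align}\label{positivity}
H(i,j)\geq -C_0\qquad\text{for all }i<j.
\end{align}
To see this, take an eigenvector for the lowest eigenvalue $E$ of $H(i,j)$ that has definite end spins. Join its right end to its left end by a path of length $\ell$, where $\ell$ is at most the number of vertices of the graph, and repeat this pattern periodically. The energy per period is at most $E+(\ell+1)\eta$. It is also non-negative, as is seen by averaging the state over shifts, and this gives \eqref{positivity}.

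\subsection{Lattice boosts}

The coefficients of $K=\sum_k k\,h_k$ are unbounded, so the evolution that it generates has a light cone that grows exponentially with time. For $T>0$ define
\begin{align}\label{Adef}
A=2^{\lceil 22\eta T\rceil}.
\end{align}

\begin{lemma}\label{lem:cone}
Let $G(t)=\sum_k g_k(t)$ be a finite sum of self-adjoint elements $g_k(t)\in\B_{[k-1,k+1]}$ which are continuous in $t$. Let $X(t)$ solve $X'(t)=\ii[G(t),X(t)]$ with $X(0)=X$. Let $|t|\leq T$, and let $m,n$ be positive integers.
\begin{enumerate}[(i)]
\item Suppose that $X\in\B_{[-n,n]}$, and that $\|g_k\|\leq\eta|k|$ for $0<|k|\leq An$. Then $X(t)$ is within $2^{1-n}\|X\|$ of an element of $\B_{[-An,An]}$ which depends on $G$ only through the $g_k$ with $|k|<An$.
\item Suppose that $X\in\B_{[Am,n]}$, and that $\|g_k\|\leq\eta k$ for $m\leq k\leq An$. Then $X(t)$ is within $2^{1-m}\|X\|$ of an element of $\B_{[m,An]}$ which depends on $G$ only through the $g_k$ with $m<k<An$.
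\end{enumerate}
\end{lemma}

Let $\Bs$ be the algebra of those $X\in\B$ for which each of the norms
\begin{align}
\|X\|_p=\|X\|+\sup_{n\geq1}\,n^p\dist(X,\B_{[-n,n]}),\qquad p=1,2,\ldots,
\end{align}
is finite. It is given the topology defined by these norms, in which the local elements are dense.

\begin{lemma}\label{lem:smooth}
Let $w_k$ be real numbers with $|w_k|\leq|k|$ for $k\neq0$. Then $D(X)=\sum_kw_k[h_k,X]$ is a continuous derivation of $\Bs$. The evolutions generated by $\sum_{|k|\leq n}w_kh_k$ converge pointwise as $n\to\infty$, both on $\B$ and on $\Bs$, to a group of automorphisms $\varphi_t$. Each norm $\|\varphi_t(X)\|_p$ is bounded by a constant times $\|X\|_p$, uniformly for bounded $t$. For $X\in\Bs$ the function $\varphi_t(X)$ is continuously differentiable in $\Bs$, with derivative $\ii D\varphi_t(X)=\ii\varphi_t(DX)$.
\end{lemma}

Both lemmas are proved in Appendix \ref{app:loc}. The estimates of Lemma \ref{lem:cone} pass to the limit $\varphi_t$. The following notation will be used for particular choices of the $w_k$:
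\begin{itemize}
\item For $w_k=1$, the derivation is $\delta=[H,\cdot\,]$, and the group is the time evolution $\beta_t$.
\item For $w_k=k$, the group is the boost $\alpha_t$.
\item For $w_k=\max(k,0)$, the group is the half-line boost $\alpha^+_t$.
\end{itemize}
The boosts about the next site are $\tilde\alpha_t=\sigma\alpha_t\sigma^{-1}$ and $\tilde\alpha^+_t=\sigma\alpha^+_t\sigma^{-1}$. Finally, define
\begin{align}
\delta_t=\alpha_t\,\delta\,\alpha_{-t},\qquad \gamma_t=\alpha_t\,\tilde\alpha_{-t}.
\end{align}
Since $K-\sigma(K)=H$, the product rule gives
\begin{align}\label{flow}
\frac{d}{dt}\gamma_t(X)=\ii\,\alpha_t\,\delta\,\tilde\alpha_{-t}(X)=\ii\,\delta_t\gamma_t(X),\qquad X\in\Bs.
\end{align}

\subsection{Transfer matrices from boosts}

So far the Yang-Baxter equation has not been used. Its role is to identify $\gamma_t$ with conjugation by an infinite row of faces. A finite row is given by
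\begin{align}
V_{m,n}(t)=R_n(t)R_{n-1}(t)\cdots R_m(t).
\end{align}

\begin{proposition}\label{prop:row}
For every $X\in\B$ and $t\in\mathbb{R}$,
\begin{align}\label{rowlim}
\lim_{\substack{m\to-\infty\\ n\to+\infty}}V_{m,n}XV_{m,n}^{-1}=\gamma_t(X),\qquad
\lim_{n\to\infty}V_{1,n}XV_{1,n}^{-1}=\alpha^+_t\tilde\alpha^+_{-t}(X).
\end{align}
Moreover, for all $s$ and $t$, both $\gamma_s$ and $\delta_s$ commute with $\sigma$ and with $\gamma_t$.
\end{proposition}

\begin{proof}
Write $V=V_{m,n}(t)$, and let $\partial_kV$ be the same product with the factor $R_k$ replaced by $R_k'$. The derivative of \eqref{YBE} at $s=0$ gives Sutherland's relation \cite{Sutherland}
\begin{align}\label{sutherland}
\ii\,(h_kV-Vh_{k+1})=\partial_kV-\partial_{k+1}V,\qquad m\leq k<n.
\end{align}
Multiply this by $k$ and sum over $k$. The right hand side sums to $V'+(m-1)\partial_mV-n\partial_nV$. Therefore $V'=\ii GV-\ii V\tilde G$, where
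\begin{align}
G=\sum_{k=m}^{n-1}k\,h_k+n\,b_n(t),\qquad
\tilde G=\sum_{k=m+1}^{n}(k-1)h_k+(m-1)R_m^{-1}b_m(t)R_m.
\end{align}
It follows that $V=W\tilde W^{-1}$, where $W'=\ii GW$, $\tilde W'=\ii\tilde G\tilde W$, and $W(0)=\tilde W(0)=1$.

The operators $G$ and $\tilde G$ agree with $K$ and $\sigma(K)$ except near and beyond the ends of the row. By Lemma \ref{lem:cone}(i), conjugation by $W$ and by $\tilde W$ converges pointwise to $\alpha_t$ and $\tilde\alpha_t$, respectively. The inverses also converge, because all of these maps are isometric automorphisms. This proves the first limit in \eqref{rowlim}. The second is obtained in the same way with $m=1$, in which case the last term of $\tilde G$ vanishes.

Since $\sigma(V_{m,n})=V_{m+1,n+1}$, the first limit shows that $\gamma_t$ commutes with $\sigma$. Now set $\theta_t=\gamma_t\sigma=\alpha_t\sigma\alpha_{-t}$. Then $\theta_t$ commutes with $\theta_0=\sigma$, and conjugating by $\alpha_s$ shows that $\theta_{s+t}$ commutes with $\theta_s$. Thus all of the $\gamma_t$ commute with each other. Differentiating these commutation relations with \eqref{flow} gives the statement for $\delta_s$.
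\end{proof}

\section{Massive and gapless chains}\label{sec:results}

\subsection{The two alternatives}

For a ground state $\omega$, let $\Hh_\omega$ be its GNS Hilbert space, with cyclic vector $\Omega$ and $\omega(X)=\langle\Omega,X\Omega\rangle$. The state is stationary (this is included in Proposition \ref{prop:doppler} below), and its Hamiltonian $H_\omega$ is the self-adjoint operator defined by
\begin{align}
e^{\ii sH_\omega}X\Omega=\beta_s(X)\Omega.
\end{align}
It is non-negative, and its spectrum consists of the excitation energies above $\omega$. The chain will be called {\it massive} if there is a constant $c>0$ such that
\begin{align}\label{massive}
\spec H_\omega\subset\{0\}\cup[c,\infty)\qquad\text{for every ground state }\omega.
\end{align}
Otherwise it will be called {\it gapless}.

\begin{theorem}\label{thm:gap}
Suppose that $R(\tau)$ is a scalar for some $\tau>0$. Then the chain is massive, and \eqref{massive} holds with
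\begin{align}\label{gapbound}
c=\frac{1}{4\tau}\,2^{-7\lceil22\eta\tau\rceil}.
\end{align}
\end{theorem}

For the second alternative, let $\mathfrak{G}$ be the unital algebra generated by all of the $h_k$. A ground state will be called {\it classical} if the operators $h_k$ commute with each other on the closure of $\mathfrak{G}\Omega$. Such a state is a mixture of states in which every local term of the Hamiltonian has a sharp value, as happens for a saturated ferromagnet.

\begin{theorem}\label{thm:gapless}
Suppose that $\inf_t\eta(t)=0$.
\begin{enumerate}[(a)]
\item Let $E_1(N)\leq E_2(N)\leq\cdots$ be the eigenvalues of the open chain $H(0,N)$, counted with multiplicity, for any admissible fixed values of the end spins $a_0$ and $a_N$. Then for every $n$, and uniformly in the end spins,
\begin{align}
\lim_{N\to\infty}\bigl(E_n(N)-E_1(N)\bigr)=0.
\end{align}
\item If at least one ground state is not classical, then the chain is gapless.
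\end{enumerate}
\end{theorem}

A solution will be called rational, trigonometric, or elliptic, if the ratios of its matrix elements extend respectively to rational functions of $t$, rational functions of $e^{\kappa t}$ for some complex $\kappa\neq0$, or elliptic functions of $t$ with a common period lattice. The two theorems cover all such solutions.

\begin{corollary}\label{cor:types}
Theorem \ref{thm:gap} applies to every elliptic solution, and to every trigonometric solution for which $\kappa$ is not real. Theorem \ref{thm:gapless} applies to every rational solution, and to every trigonometric solution for which $\kappa$ is real.
\end{corollary}

\begin{proof}
Consider the linear map $M(t)\colon X\mapsto R(t)XR(t)^{-1}$ on all matrices indexed by two-step paths. Its entries are rational functions of the ratios of the entries of $R(t)$, so they are meromorphic functions of the same type. In a basis of Hermitian matrices these entries are real for real $t$. Hence if $w$ is a period of $M$, then so is $\overline{w}$.

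For an elliptic solution, or for non-real $\kappa$, there is a period with $\re w>0$. Then $\tau=w+\overline{w}$ is a real period, so $M(\tau)=1$ and $R(\tau)$ is a scalar.

In the other cases the entries of $M(t)$ are rational functions of $t$, or of a real exponential, and they are bounded on the real axis. Thus $M'(t)\to0$ as $t\to+\infty$. Since $M'(t)M(t)^{-1}=\ii[b(t),\cdot\,]$, this means that $\eta(t)\to0$.
\end{proof}

\subsection{Examples}

Some applications of Corollary \ref{cor:types} are listed in Table \ref{table}. The details for each case are given in Section \ref{sec:explicit}.

\begin{table}[htb!]
\centering
\begin{tabular}{l|l|l}
Model & Type & Infinite chain\\
\hline
Eight-vertex & elliptic & massive\\
Andrews-Baxter-Forrester & elliptic & massive\\
Restricted Jimbo-Miwa-Okado, types $A,B,C,D$ & elliptic & massive\\
Dilute $A_L$ & elliptic & massive\\
Temperley-Lieb, $\nn>2$ & trigonometric & massive\\
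Temperley-Lieb, $1<\nn<2$ & trigonometric & gapless\\
Temperley-Lieb, $\nn=2$ & rational & gapless\\
Takhtajan-Babujian, any spin & rational & gapless\\
\hline
\end{tabular}
\caption{Examples, for parameters at which \eqref{usual} holds. The massive cases are valid for both signs of the Hamiltonian, and the gapless cases are for the antiferromagnetic sign.}
\label{table}
\end{table}

\subsubsection{Remarks}

\begin{enumerate}

\item
Theorem \ref{thm:gap} also covers phases with broken translation symmetry, such as N\'eel or dimerised phases. The average over shifts of a periodic state of minimal mean energy is a ground state $\omega$. Any state dominated by a multiple of $\omega$ is stationary, and its Hamiltonian is a restriction of $H_\omega$ (see \cite[Ch.~5]{BR}). For the same reason, a gapless chain has a single ground state whose spectrum accumulates at zero, which is obtained as a countable convex combination of ground states.

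\item
The constants in \eqref{gapbound} have not been optimised, but an exponential dependence on $\eta\tau$ is to be expected. It is found in the Bethe ansatz gap of the antiferromagnetic XXZ chain near its isotropic point \cite{dCG}, where $\eta\tau\to\infty$.

\item
Theorem \ref{thm:gap} does not assert that zero is a simple eigenvalue of $H_\omega$. This would be false in general, since the ferromagnetic Temperley-Lieb chains with $\nn>2$ have exponentially many states of lowest energy. The theorem concerns the infinite chain, and it makes no statement about edge states, or about states of a finite ring that carry a kink.

\item
The first part of Theorem \ref{thm:gapless} is of Lieb-Schultz-Mattis type, in that the low-lying levels are allowed to be exactly degenerate. It needs no symmetry, and it produces an unbounded number of such levels.

\end{enumerate}

\section{Mass gap from IRF}\label{sec:proofs}

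\subsection{Energy of a boosted interval}

Fix $T>0$, with $A$ given by \eqref{Adef}. For a positive integer $L$, consider the energies of three nested intervals
\begin{align}\label{nested}
\mathcal{E}_0=H(A^2L,2A^2L),\qquad \mathcal{E}_1=H(AL,2A^3L),\qquad \mathcal{E}_2=H(L,2A^4L).
\end{align}

\begin{lemma}\label{lem:sandwich}
There is a constant $C$, independent of $L$, such that for $|t|\leq T$
\begin{align}\label{sandwich}
\frac{1}{2A}\,\mathcal{E}_0-C\ \leq\ \alpha_t(\mathcal{E}_1)\ \leq\ 2A^3\,\mathcal{E}_2+C.
\end{align}
\end{lemma}

\begin{proof}
Let $v_k\geq0$ be finitely supported, and suppose that each level set $\{k:v_k>y\}$ is a union of at most $r$ intervals. Integrating \eqref{positivity} over $y$ gives
\begin{align}\label{layers}
\sum_kv_kh_k\geq-rC_0\max_kv_k.
\end{align}
Let $n>Am$, and let $F=\sum_{m<k<An}k\,h_k$ be a truncation of the boost. The coefficients of $F-Am\,H(Am,n)$ satisfy the above conditions with $r=2$, and those of $An\,H(m,An)-F$ satisfy them with $r=1$. In both cases they are at most $An$. Thus
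\begin{align}
Am\,H(Am,n)\leq F+2C_0An,\qquad F\leq An\bigl(H(m,An)+C_0\bigr).
\end{align}
Conjugation by $e^{\ii tF}$ leaves $F$ unchanged, and so
\begin{align}
e^{\ii tF}H(Am,n)\,e^{-\ii tF}\leq\frac nm\bigl(H(m,An)+3C_0\bigr).
\end{align}
By Lemma \ref{lem:cone}(ii), the left hand side and $\alpha_t(H(Am,n))$ are both within $2^{1-m}\eta n$ of the same operator. Therefore
\begin{align}\label{onestep}
\alpha_t\bigl(H(Am,n)\bigr)\leq\frac nm\bigl(H(m,An)+3C_0\bigr)+2^{2-m}\eta n,\qquad|t|\leq T.
\end{align}
The choice $(m,n)=(L,2A^3L)$ gives the upper bound in \eqref{sandwich}. The choice $(m,n)=(AL,2A^2L)$, with $-t$ in place of $t$, bounds $\alpha_{-t}(\mathcal{E}_0)$ by $2A\mathcal{E}_1$ plus a constant. Applying $\alpha_t$ to this gives the lower bound.
\end{proof}

\subsection{A bound for the Doppler effect}

The additive constant in \eqref{sandwich} would hide a small gap, and it has to be removed. This is possible because $\delta_t$ commutes with $\sigma$, so that an excitation can be repeated many times at the same cost for each copy. Similar repetitions are used in the characterisation of ground states by their mean energy \cite{BKR}, and in the theory of passive states \cite{PW}.

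\begin{proposition}\label{prop:doppler}
Let $\omega$ be a ground state, and let $|t|\leq T$. Then $\omega\circ\delta_t=0$, $\omega\circ\gamma_t=\omega$, and $\omega\circ\alpha_t$ is a ground state. Moreover, for every $X\in\Bs$,
\begin{align}\label{doppler}
0\ \leq\ \frac{1}{2A}\,\omega\bigl(X^*\delta(X)\bigr)\ \leq\ \omega\bigl(X^*\delta_t(X)\bigr)\ \leq\ 2A^3\,\omega\bigl(X^*\delta(X)\bigr).
\end{align}
\end{proposition}

\begin{proof}
Call a finite family $Z=(Z_a)$ of local operators an {\it operation} if $\sum_aZ_a^*Z_a=1$. Associate with it the state $\mu$ and the energy cost $\Delta_t(Z)$, given by
\begin{align}
\mu(Y)=\sum_a\omega(Z_a^*YZ_a),\qquad \Delta_t(Z)=\sum_a\omega\bigl(Z_a^*\delta_t(Z_a)\bigr).
\end{align}
By Proposition \ref{prop:row} and the $\sigma$-invariance of $\omega$, the cost is unchanged when $Z$ is shifted. The proof has four steps.

\begin{enumerate}

\item
Take $L$ to be large, and shift $Z$ to the middle of the interval $[A^2L,2A^2L]$. Then $\delta(Z_a)=[\mathcal{E}_0,Z_a]=[\mathcal{E}_2,Z_a]$. Since $\omega(\mathcal{E}_j)=0$ by \eqref{norm},
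\begin{align}\label{cost0}
\Delta_0(Z)=\mu(\mathcal{E}_0)=\mu(\mathcal{E}_2).
\end{align}
For the boosted cost, write $\delta_t(Z_a)=\sum_k\alpha_t\bigl([h_k,\alpha_{-t}(Z_a)]\bigr)$, and consider the terms for which $h_k$ does not appear in $\mathcal{E}_1$.

For large $L$ the operators $Z_a$ lie in $\B_{[A(AL+1),\,2A^2L-1]}$. By Lemma \ref{lem:cone}(ii), each such term is $O(2^{-AL})$, and there are $O(L)$ of them with $|k|\leq2A^3L$. The terms with $|k|>2A^3L$ are $O(2^{-|k|/A})$, by Lemma \ref{lem:cone}(i) with $n=\lfloor(|k|-1)/A\rfloor$. Thus their total tends to zero, and
\begin{align}\label{costt}
\Delta_t(Z)=\lim_{L\to\infty}\Bigl(\mu\bigl(\alpha_t(\mathcal{E}_1)\bigr)-\omega\bigl(\alpha_t(\mathcal{E}_1)\bigr)\Bigr).
\end{align}
In particular, $\Delta_t(Z)$ is real.

\item
Evaluating \eqref{sandwich} in the state $\omega$ gives
\begin{align}\label{vacuum}
\bigl|\omega\bigl(\alpha_t(\mathcal{E}_1)\bigr)\bigr|\leq C.
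\end{align}
Evaluating it in the state $\mu$, and using \eqref{positivity} and \eqref{cost0}--\eqref{vacuum}, shows that each of
\begin{align}\label{three}
\Delta_0(Z),\qquad \Delta_t(Z)-\frac{1}{2A}\Delta_0(Z),\qquad 2A^3\Delta_0(Z)-\Delta_t(Z),
\end{align}
is bounded below by a constant which is independent of $Z$.

\item
The products $Z_a\sigma^\ell(Z_b)$ form another operation. By the Leibniz rule its cost is
\begin{align}
\sum_b\omega\bigl(\sigma^\ell(Z_b)^*\,Y\,\sigma^\ell(Z_b)\bigr)+\Delta_t(Z),\qquad Y=\sum_aZ_a^*\delta_t(Z_a).
\end{align}
As $\ell\to\infty$, the commutator of $Y$ with $\sigma^\ell(Z_b)$ tends to zero, so this cost tends to $2\Delta_t(Z)$. The same holds for $t=0$. If any of the quantities \eqref{three} were negative, then repeated doubling would make it arbitrarily negative, contradicting step 2. Hence all three are non-negative, and so is $\Delta_t(Z)$.

\item
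Let $X$ be local and self-adjoint. The operation which consists of the single unitary $e^{\ii\varepsilon X}$ has cost $\ii\varepsilon\,\omega(\delta_t(X))+O(\varepsilon^2)$. This is non-negative for both signs of $\varepsilon$, and it follows that $\omega\circ\delta_t=0$.

Now let $X$ be any local element, and take $Z_1=\varepsilon X$ and $Z_2=(1-\varepsilon^2X^*X)^{1/2}$ for small $\varepsilon$. The cost is
\begin{align}
\varepsilon^2\Bigl(\omega\bigl(X^*\delta_t(X)\bigr)-\tfrac12\,\omega\bigl(\delta_t(X^*X)\bigr)\Bigr)+O(\varepsilon^4)=\varepsilon^2\,\omega\bigl(X^*\delta_t(X)\bigr)+O(\varepsilon^4).
\end{align}
Then step 3 gives \eqref{doppler} for local $X$. Both conclusions extend to $\Bs$ by continuity.

\end{enumerate}

Finally, $\omega\circ\gamma_t=\omega$ follows from \eqref{flow}. Since $\alpha_t\sigma=\gamma_t\sigma\alpha_t$, the state $\omega\circ\alpha_t$ is $\sigma$-invariant. Its energy per site is zero by \eqref{vacuum}, because the number of terms in $\mathcal{E}_1$ is unbounded. Thus it is a ground state.
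\end{proof}

The case $t=0$ shows that $\omega$ is invariant under $\beta_s$, and that $H_\omega\geq0$. The subspace $\mathcal{D}=\Bs\Omega$ is dense and invariant under $e^{\ii sH_\omega}$, and $H_\omega X\Omega=\delta(X)\Omega$ on it. Hence $\mathcal{D}$ is a core for $H_\omega$.

\subsection{Periodic solutions: proof of Theorem \ref{thm:gap}}

Take $T=\tau$, and let $\omega$ be a ground state. By Proposition \ref{prop:doppler},
\begin{align}
\Gamma_tX\Omega=\gamma_t(X)\Omega,\qquad q_t(X\Omega,Y\Omega)=\omega\bigl(X^*\delta_t(Y)\bigr),
\end{align}
define a unitary operator $\Gamma_t$ on $\Hh_\omega$ and a Hermitian form $q_t$ on $\mathcal{D}$. Since $\gamma_t$ commutes with $\delta$ and preserves $\Bs$, the operator $\Gamma_t$ commutes with $H_\omega$. Since $R(\tau)$ is a scalar, \eqref{rowlim} gives
\begin{align}\label{return}
\Gamma_\tau=1.
\end{align}

Set $c_-=1/(2A)$ and $c_+=2A^3$. For $0\leq t\leq\tau$, the inequality \eqref{doppler} and the Cauchy-Schwarz inequality give
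\begin{align}\label{forms}
q_t(\psi,\psi)\geq c_-\|H_\omega^{1/2}\psi\|^2,\qquad |q_t(\phi,\psi)|\leq c_+\|H_\omega^{1/2}\phi\|\,\|H_\omega^{1/2}\psi\|,
\end{align}
while \eqref{flow} gives
\begin{align}\label{integral}
\langle\phi,(\Gamma_t-1)\psi\rangle=\ii\int_0^tq_s(\phi,\Gamma_s\psi)\,ds.
\end{align}
Because $\mathcal{D}$ is a core, the forms $q_t$ and the relations \eqref{forms} and \eqref{integral} extend by continuity to the domain of $H_\omega^{1/2}$.

Now let $E>0$ belong to $\spec H_\omega$. Let $\psi$ be a unit vector in the spectral subspace for $[E-\varepsilon,E+\varepsilon]$, where $0<\varepsilon<E$. This subspace is invariant under every $\Gamma_t$, and on it the norm of the form $q_s$ is at most $c_+(E+\varepsilon)$. Taking $\phi=(\Gamma_t-1)\psi$ in \eqref{integral} then gives
\begin{align}
\|(\Gamma_t-1)\psi\|\leq c_+(E+\varepsilon)\,t.
\end{align}
It follows that
\begin{align}
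\re q_s(\psi,\Gamma_s\psi)=q_s(\psi,\psi)+\re q_s\bigl(\psi,(\Gamma_s-1)\psi\bigr)\geq c_-(E-\varepsilon)-c_+^2(E+\varepsilon)^2s.
\end{align}
By \eqref{return} and \eqref{integral}, the integral of the left hand side over $[0,\tau]$ is zero. Letting $\varepsilon\to0$ leaves $c_-E\tau\leq\tfrac12c_+^2E^2\tau^2$, which is
\begin{align}
E\geq\frac{2c_-}{c_+^2\tau}=\frac{1}{4A^7\tau}.
\end{align}
With \eqref{Adef}, this is the bound \eqref{gapbound}. \hfill$\square$

\subsection{Non-periodic solutions: proof of Theorem \ref{thm:gapless}}

The proof rests on the fact that boosted operators are almost conserved when $\eta(t)$ is small. Write $H_+=\sum_{k\geq1}h_k$ for the Hamiltonian of the half-line.

\begin{lemma}\label{lem:almost}
For all $t\in\mathbb{R}$, $X\in\B_{[0,\ell]}$, and $k\in\mathbb{Z}$,
\begin{align}\label{almost}
\bigl\|[H_+,\alpha^+_{-t}(X)]\bigr\|\leq\ell\,\eta(t)\,\|X\|,\qquad \|\delta_t(h_k)\|\leq4\,\eta(t)\,\|h\|.
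\end{align}
\end{lemma}

\begin{proof}
The element $X$ commutes with $R_k$ for $k>\ell$. Thus the inverse of the second limit in \eqref{rowlim} is
\begin{align}
\tilde\alpha^+_t\alpha^+_{-t}(X)=V^{-1}XV,\qquad V=V_{1,\ell}(t).
\end{align}
The derivative of the left hand side is $-\ii\,\tilde\alpha_t^+\bigl([H_+,\alpha^+_{-t}(X)]\bigr)$. The derivative of the right hand side is $V^{-1}[X,V'V^{-1}]V$, where $-\ii V'V^{-1}$ is a sum of $\ell$ unitary conjugates of the $b_k(t)$. Each of these is within $\eta(t)/2$ of a scalar, and this proves the first inequality.

For the second inequality it is enough to take $k=1$, since $\delta_t$ commutes with $\sigma$. The terms $h_j$ with $j<0$ commute with every $\B_{[0,n]}$. Therefore $\alpha_{-t}(h_1)=\alpha_{-t}^+(h_1)$, and
\begin{align}\label{split}
\|\delta_t(h_1)\|=\|\delta(\alpha^+_{-t}(h_1))\|\leq\bigl\|[H_+,\alpha^+_{-t}(h_1)]\bigr\|+\bigl\|[\alpha^+_t(h_0),h_1]\bigr\|.
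\end{align}
The first term is at most $2\eta(t)\|h\|$ by the first inequality.

The automorphism $\tilde\alpha^+_t$ fixes $h_0$, so $\alpha^+_t(h_0)=\lim_nV_{1,n}h_0V_{1,n}^{-1}$ by \eqref{rowlim}. Hence the second term in \eqref{split} equals $\|[h_0,V^{-1}h_1V]\|$, where now $V=V_{1,2}(t)$. By \eqref{sutherland}, the operator $V^{-1}h_1V-h_2$ is a difference of unitary conjugates of $b_1(t)$ and $b_2(t)$, so its norm is at most $\eta(t)$. Since $h_0$ commutes with $h_2$, the second term is also at most $2\eta(t)\|h\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gapless}(a)]
The algebra $\B_{[0,\ell]}$ is a direct sum of matrix algebras, whose sizes are the non-zero entries of the $\ell$-th power of the adjacency matrix of the graph. The graph is strongly connected and is not a cycle, so the smallest of these sizes tends to infinity with $\ell$, by the Perron-Frobenius theorem. Given $n$ and $\varepsilon>0$, choose $\ell$ such that every size is at least $n$, and then choose $t$ such that $\ell\,\eta(t)<\varepsilon$.

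Let $\pi_r$ be the restriction to $\B_{[0,\ell]}$ of the evolution for time $-t$ generated by $\sum_{k=1}^rk\,h_k$, where $r\geq\ell$. This is a unital $*$-homomorphism into $\B_{[0,r+1]}$. By Lemma \ref{lem:smooth} it converges in $\Bs$ to $\alpha^+_{-t}$, and the convergence is uniform on the unit ball of the finite-dimensional algebra $\B_{[0,\ell]}$. Then by \eqref{almost}, for some fixed large $r$ and all $N\geq r+2$,
\begin{align}
\bigl\|[H(0,N),\pi_r(X)]\bigr\|=\bigl\|[H_+,\pi_r(X)]\bigr\|\leq\varepsilon\|X\|,\qquad X\in\B_{[0,\ell]}.
\end{align}

Let $\overline{H}$ be the average of $\pi_r(w)H(0,N)\pi_r(w)^*$ over the unitary group of $\B_{[0,\ell]}$. It satisfies $\|\overline{H}-H(0,N)\|\leq\varepsilon$, and it commutes with the image of $\pi_r$. All of these operators preserve $a_0$ and $a_N$. For fixed end spins, each eigenspace of $\overline{H}$ carries a unital representation of $\B_{[0,\ell]}$, and so has dimension at least $n$. The min-max principle now gives $E_n(N)-E_1(N)\leq2\varepsilon$.
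\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gapless}(b)]
Suppose that \eqref{massive} holds, and let $\omega$ be any ground state. It will be shown that $\omega$ is classical.

By Proposition \ref{prop:doppler}, $\omega\circ\alpha_t$ is a ground state for each $t$. Its GNS representation is that of $\omega$ composed with $\alpha_t$. Its Hamiltonian is then the closure $H_{\omega,t}$ of the operator $X\Omega\mapsto\delta_t(X)\Omega$ on $\mathcal{D}$, and so $\spec H_{\omega,t}\subset\{0\}\cup[c,\infty)$. By \eqref{doppler}, the forms of $H_{\omega,t}$ and $H_\omega$ are comparable on the common core $\mathcal{D}$, so the two operators have the same kernel. If $P$ is the projection onto this kernel, then
\begin{align}
c\,\|(1-P)X\Omega\|\leq\|H_{\omega,t}X\Omega\|\leq\|\delta_t(X)\|,\qquad X\in\Bs.
\end{align}
For $X\in\mathfrak{G}$, the right hand side is at most a constant times $\eta(t)$, by \eqref{almost} and the Leibniz rule. Thus $\delta(X)\Omega=0$ for all $X\in\mathfrak{G}$.

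For $X,Y\in\mathfrak{G}$ this implies that $\delta(X)Y\Omega=\delta(XY)\Omega-X\delta(Y)\Omega=0$. Hence $\delta(h_k)$ vanishes on the closure $\mathcal{K}$ of $\mathfrak{G}\Omega$, which means that on $\mathcal{K}$
\begin{align}
[h_{k-1},h_k]=[h_k,h_{k+1}].
\end{align}
Let $J$ be the common value of these commutators. It commutes with $h_0$, since $J=[h_2,h_3]$. Take a faithful trace on the finite-dimensional algebra generated by $h_0$ and $h_1$ on $\mathcal{K}$. Then $\tr J^2=\tr\bigl(J[h_0,h_1]\bigr)=\tr\bigl([J,h_0]h_1\bigr)=0$. Since $J$ is skew-adjoint, it follows that $J=0$, and $\omega$ is classical.
\end{proof}

\subsection{Explicit cases}\label{sec:explicit}

\subsubsection{Elliptic cases}

The eight-vertex model \cite{Baxter}, the Andrews-Baxter-Forrester models \cite{ABF}, the restricted Jimbo-Miwa-Okado models \cite{JMO}, and the dilute $A_L$ models \cite{WNS}, each satisfy the Yang-Baxter equation, the initial condition, and the inversion relation. Thus \eqref{usual} holds for the ranges of parameters in which their face operators are real and symmetric.

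For the eight-vertex model, the ratios of the weights are elliptic functions for any value of the crossing parameter. For the restricted face models, the weights are sums of products of theta functions with arguments $\pm u+c$, where $c$ is a rational multiple of the real period. Under a shift of $u$ by the imaginary period, the weights acquire a common factor up to roots of unity, so their ratios are elliptic functions for a sublattice.

By Corollary \ref{cor:types}, these chains are massive at every non-critical value of the elliptic nome in the above ranges, however close it is to the critical point, and for both signs of the Hamiltonian. This includes the off-critical dilute $A_3$ chain, whose excitations were found in \cite{BNW}, with the use of a string hypothesis, to have the $E_8$ mass ratios of the Ising model in a magnetic field.

\subsubsection{Trigonometric cases}

Let $e_k$ be self-adjoint Temperley-Lieb generators, so that $e_k^2=\nn e_k$ and $e_ke_{k\pm1}e_k=e_k$. These exist on the paths of any finite connected undirected graph, where $\nn$ is the largest eigenvalue of the adjacency matrix \cite{Pasquier}. Assume that $\nn>1$. For $\nn<2$ the face operator is
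\begin{align}
U_k(u)=1+\frac{\sin u}{\sin(\lambda-u)}\,e_k,\qquad \nn=2\cos\lambda.
\end{align}
For $\nn>2$ the trigonometric functions are replaced by hyperbolic functions, and for $\nn=2$ the coefficient of $e_k$ is $u/(1-u)$. Setting $u=\ii t$ shows that Theorem \ref{thm:gap} applies for $\nn>2$, with $\tau=\pi$, and that Theorem \ref{thm:gapless} applies for $\nn\leq2$.

It remains to check that the antiferromagnet $H=-\sum_ke_k$ has no classical ground state. If the $e_k$ commute on an invariant subspace, then the above relations give $e_k=\nn e_ke_{k+1}=e_{k+1}$ there. Hence $(\nn^2-1)e_k=0$, so $e_k=0$ on that subspace. This is the largest possible energy, not the smallest.

The antiferromagnet is therefore massive exactly when $\nn>2$. For $\nn=\sqrt{q}$ this agrees with the known threshold $q=4$ for the self-dual Potts model \cite{DGHMT,ADW}, which provides an independent check of both theorems.

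\subsubsection{Rational cases}

Let $\Pi_j$ be the projection onto total spin $j$ for a pair of spins $s$, where $s$ is any positive integer or half-integer. The $SU(2)$-invariant solution \cite{KRS} and its Hamiltonian \cite{Takhtajan,Babujian} are given, up to an additive constant in $h$, by
\begin{align}
U(u)=\sum_{j=0}^{2s}\Pi_j\prod_{l=1}^j\frac{l+u}{l-u},\qquad h=\sum_{j=0}^{2s}\Pi_j\sum_{l=1}^j\frac2l.
\end{align}
Theorem \ref{thm:gapless}(a) applies directly. For part (b), suppose that $\omega$ is a classical ground state, and let $\mathcal{K}$ be the closure of $\mathfrak{G}\Omega$.

The eigenvalues of $h$ are distinct, so the transposition $P_k$ of two neighbouring spins is a polynomial in $h_k$. The $P_k$ then commute on $\mathcal{K}$, and by the braid relation they coincide there. Their common value cannot have the eigenvalue $-1$, because there are no antisymmetric tensors of rank $2s+2$. Thus $P_k=1$ on $\mathcal{K}$, and $h_{k+1}=P_kP_{k+1}h_kP_{k+1}P_k$ agrees with $h_k$ on $\mathcal{K}$.

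It follows that $\omega$ is invariant under finite permutations. By St\o rmer's theorem \cite{Stormer}, such a state is a mixture of product states with identical factors. The factors are pure states $\phi$, because $\omega(P_k)=1$. The equality $\omega(h_1^2)=\omega(h_1h_3)$ then shows that almost every $\phi\otimes\phi$ is an eigenvector of $h$.

The spin-$2s$ component of $\phi\otimes\phi$ is the square of $\phi$, regarded as a binary form, and so it is non-zero. Hence $\omega(h_k)$ is the largest eigenvalue of $h$, which is a contradiction. The chain is therefore gapless for every $s$, including the integer values to which the Lieb-Schultz-Mattis theorem does not apply.

\section{Conclusion}

It has been shown that for a unitary solution of the IRF Yang-Baxter equation, a real period of the weights forces a mass gap. For rational and trigonometric solutions without such a period the gap closes, with the possible exception of chains whose ground states are all classical. This gives a direct physical meaning to the division of solutions into elliptic, trigonometric, and rational types. The Yang-Baxter equation enters only through Sutherland's relation \eqref{sutherland}, and the gap is obtained without any information about the eigenvectors.

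Several questions are left open. The argument does not determine the exact mass or the number of ground states, and it does not treat almost periodic solutions that have no exact period. It would also be natural to ask whether the dichotomy can be read directly from the Hamiltonian, in the way that integrability itself has recently been characterised \cite{SSI}.

Two further extensions would bring the results closer to the models of \cite{Kels}. The first is to continuous spins, such as the master solution of the star-triangle relation \cite{BS}, where the local Hamiltonian is unbounded and the estimates of Section \ref{sec:proofs} would have to be replaced by relative bounds. The second is to solutions without the difference property, such as the chiral Potts model, where the boost also changes the Hamiltonian through its dependence on the rapidity.

\begin{appendices}
\numberwithin{equation}{section}

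\section{Locality estimates}\label{app:loc}

The argument below is that of Lieb and Robinson \cite{LR}, applied on successive dyadic scales.

\subsection{Proof of Lemma \ref{lem:cone}}

Let $X\in\B_{[i,j]}$, and assume that $t\geq0$, the other sign being the same. Let $\B_{[k,\infty)}$ be the closure of the union of the $\B_{[k,n]}$, and define
\begin{align}
u_k(t)=\sup\bigl\{\|[X(t),Y]\|\ :\ Y\in\B_{[k,\infty)},\ \|Y\|\leq1\bigr\}.
\end{align}
The evolution generated by $G-g_k$ preserves $\B_{[k,\infty)}$, because the terms $g_l$ with $l<k$ commute with this algebra, and those with $l>k$ belong to it. Pass to the corresponding interaction picture, and use $g_k\in\B_{[k-1,\infty)}$. This gives
\begin{align}
u_k(t)\leq u_k(0)+2\int_0^t\|g_k(s)\|\,u_{k-1}(s)\,ds.
\end{align}
Here $u_k(0)=0$ for $k\geq j$, and $u_{j-1}\leq2\|X\|$. If $\|g_k\|\leq M$ for $j\leq k\leq j+r$, then iteration gives
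\begin{align}\label{iterate}
u_{j+r-1}(t)\leq2\|X\|\,\frac{(2Mt)^r}{r!}.
\end{align}
There is a similar estimate on the left, if $\|g_k\|\leq M'$ for $i-r'\leq k\leq i$.

Let $\tilde X(t)\in\B_{[i-r',j+r]}$ be the evolution of $X$ under only those terms $g_k$ with $i-r'<k<j+r$. The only omitted terms that may fail to commute with $\tilde X(t)$ are $g_{j+r}$ and $g_{i-r'}$. Then Duhamel's formula, together with \eqref{iterate} for $\tilde X$, gives
\begin{align}\label{duhamel}
\|X(t)-\tilde X(t)\|\leq\|X\|\left(\frac{(2Mt)^{r+1}}{(r+1)!}+\frac{(2M't)^{r'+1}}{(r'+1)!}\right).
\end{align}
If $r\geq11Mt$ and $r'\geq11M't$, then the inequality $n!\geq(n/e)^n$ bounds the right hand side by $(2^{-r-1}+2^{-r'-1})\|X\|$.

Now divide the time interval into $\lceil22\eta T\rceil$ steps, each of length at most $1/(22\eta)$. At each step apply \eqref{duhamel} to the current approximation, which has the same norm as $X$.

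For part (i), an element of $\B_{[-n',n']}$ is treated with $r=r'=n'$ and $M=M'=2\eta n'$. The result lies in $\B_{[-2n',2n']}$, and the error is at most $2^{-n'}\|X\|$. The errors for $n'=n,2n,4n,\ldots$ sum to at most $2^{1-n}\|X\|$.

For part (ii), an element of $\B_{[2m',n']}$ is treated with $r'=m'$, $M'=2\eta m'$, $r=n'$, and $M=2\eta n'$. The result lies in $\B_{[m',2n']}$. The values of $m'$ that occur are $Am/2,\ldots,2m,m$, and the values of $n'$ are $n,2n,\ldots,An/2$. The errors sum to at most $2^{1-m}\|X\|$. \hfill$\square$

\subsection{Proof of Lemma \ref{lem:smooth}}

For a local element, Lemma \ref{lem:cone}(i) and \eqref{norm} show that the truncated evolutions form a Cauchy sequence, uniformly for $|t|\leq T$. They are isometric, so they converge on all of $\B$ to a strongly continuous group of automorphisms $\varphi_t$.

Approximating a general $X$ by an element of $\B_{[-n,n]}$ gives
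\begin{align}
\dist\bigl(\varphi_t(X),\B_{[-An,An]}\bigr)\leq\dist(X,\B_{[-n,n]})+2^{2-n}\|X\|,
\end{align}
and the same inequality holds for each truncated evolution. This gives the stated bounds on the norms $\|\cdot\|_p$. A sequence which is bounded for $\|\cdot\|_{p+1}$ and converges for $\|\cdot\|$ also converges for $\|\cdot\|_p$. Hence the truncated evolutions converge on $\Bs$, and $\varphi_t(X)$ is continuous in $\Bs$.

For $|k|\geq2$ the term $h_k$ commutes with $\B_{[1-|k|,|k|-1]}$, so that
\begin{align}
\|[h_k,X]\|\leq2\eta\,\dist\bigl(X,\B_{[1-|k|,|k|-1]}\bigr).
\end{align}
Splitting the sum for $D(X)$ at $|k|=n$ then shows that $\|D(X)\|_p$ is bounded by a constant times $\|X\|_{p+3}$.

Finally, the identity
\begin{align}
\varphi_t(X)-X=\ii\int_0^t\varphi_s(DX)\,ds
\end{align}
holds for local $X$ as the limit of the corresponding identities for the truncations, and it extends to $\Bs$ by continuity. This gives the derivative $\ii\varphi_t(DX)$, and the group property shows that this is equal to $\ii D\varphi_t(X)$. \hfill$\square$

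\end{appendices}

\end{document}
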